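\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\HH}{\mathbb H}\newcommand{\FF}{\mathbb F}
\newcommand{\CaD}{\mathcal D}\newcommand{\MF}{\mathcal M_F}
\newcommand{\ka}{\mathfrak a}\newcommand{\kg}{\mathfrak g}\newcommand{\kk}{\mathfrak k}
\newcommand{\kp}{\mathfrak p}\newcommand{\kz}{\mathfrak z}\newcommand{\ku}{\mathfrak u}
\newcommand{\ksl}{\mathfrak{sl}}\newcommand{\kso}{\mathfrak{so}}
\newcommand{\ksp}{\mathfrak{sp}}\newcommand{\kgl}{\mathfrak{gl}}
\newcommand{\gep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\rank}{rank}

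\begin{document}

\title[Integrability on symmetric spaces]{$b$-Functions and the Regularity Theorem for Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Galina and Laurent deduced the local integrability of invariant
eigendistributions from a bound on the roots of the $b$-functions of the
Hotta--Kashiwara module. We compute the smallest root for every symmetric
pair and every stratum. For every real form we find the exact range of $p$
in which all invariant eigendistributions on the tangent space are locally
$L^p$. We then list the semisimple symmetric spaces on which
Harish-Chandra's regularity theorem is true.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X=G_\R/H$ be a semisimple symmetric space, with tangent space $\kp_\R$.
An \textsl{invariant eigendistribution} on $X$ is an $H$-invariant
distribution on which the $G_\R$-invariant differential operators act by
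scalars. Spherical characters are of this kind. The definition on $\kp_\R$
uses the invariant operators with constant coefficients. If $X$ is a group,
these distributions are locally integrable by Harish-Chandra's regularity
theorem \cite{HC}. In general they are not: the wave equation on $\R^{3,1}$
has an invariant solution carried by the light cone.

Sekiguchi \cite{SEKI} attached a number $\lambda(x)$ to each $x\in\kp$ and
singled out the ``nice'' pairs, which have no eigendistribution supported by
the singular set. Levasseur and Stafford \cite{LS} treated this question
algebraically, and their result was extended to the larger class of robust
pairs in \cite{BLNS,BNS}. Integrability on $\kp_\R$ is due to Galina and
Laurent \cite{GL}. Their main theorem is a lower bound for the roots of the
$b$-functions of the Hotta--Kashiwara module. They obtain local
integrability when $\lambda>0$ on the whole complex space, together with a
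sufficient condition for $L^p_{loc}$. The case of nice pairs is credited to
them by Harinck \cite{HAR}, who gives another approach to
$(\kgl_4(\R),\kgl_2(\R)\times\kgl_2(\R))$. For characters of groups, Glazer,
Gordon and Hendel \cite{GGH} give an exponent depending on the absolute root
system, and exact exponents for Fourier transforms of stable Richardson
orbits.

The purpose of this paper is to replace these bounds and sufficient
conditions by exact statements:

(i) We compute the smallest root of the $b$-function along each stratum, in
terms of nilpotent orbits and also of characters of the Weyl group. This
corrects the bound stated in \cite{GL} (remark \ref{rem:GL}).

(ii) For each real form, we give a necessary and sufficient condition on $p$
for all invariant eigendistributions on $\kp_\R$ to be $L^p_{loc}$.

(iii) We show that the regularity theorem holds on $\kp_\R$ exactly for the
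nice pairs, the Riemannian pairs and three families of Grassmannians.

(iv) We show that the same list answers the question on $X$ itself.

Several ideas are borrowed. The Fourier transform argument of lemma
\ref{lem:hom}(a) comes from \cite{GL}. Scaling transversally to nilpotent
orbits goes back to Atiyah \cite{ATI}, and the study of the leading term of
an expansion to Barbasch and Vogan \cite{BV}. Our admissible families are a
uniform version of Laurent's modules of (H-C)-type \cite{LAU}.

The first section states the results. The second studies the growth of
distribution solutions and proves (ii). The third contains the proofs of
(i), (iii) and (iv).

\section{The main results}

\subsection{Symmetric pairs}\label{sec:not}

Let $\kg=\kk\oplus\kp$ be a complex reductive symmetric pair, with
involution $\sigma$, invariant form $\kappa$ and connected group $K$. We
refer to \cite{KR} for the geometry of $\kp$. We write $\tau(\kk)$ for the
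vector fields of the action and $\theta$ for the Euler vector field.
``Invariant'' means annihilated by $\tau(\kk)$. If $F$ is a proper ideal of
finite codimension in $S(\kp)^K$, the Hotta--Kashiwara module is
$\MF=\CaD_\kp/(\CaD_\kp\tau(\kk)+\CaD_\kp F)$.

For $s\in\kp$ semisimple, write $\kp^s=\kz_s\oplus\kp_s$, where $\kz_s$ is
central in $\kg^s$ and $\kp_s=\kp\cap[\kg^s,\kg^s]$. We call $\kp_s$ a
\textsl{slice}. Let $x=s+n$ be a Jordan decomposition and $(h,n,y)$ a normal
$\ksl_2$-triple in $\kg^s$, with $h=y=0$ if $n=0$. Let
$-\lambda_1,\dots,-\lambda_r$ be the eigenvalues of $h$ on $\kp_s^y$. Put
$$d(x)=\dim\kp_s,\qquad t(x)=\sum_j(1+\lambda_j/2),\qquad
\lambda(x)=2t(x)-d(x),$$
$$\beta_s=\min\{\,t(s+n)-\dim\kp_s\mid n\in\kp_s\text{ nilpotent}\,\}.$$
Taking $n=0$ shows that $\beta_s\le0$.

Near $x$ we use the coordinates $\exp(a)(z+n+w)$, where $a$ is in a
complement of $\kk^x$ in $\kk$, $z\in\kz_s$ and $w\in\kp_s^y$. We call
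$\{a=0\}$ the \textsl{transversal}. The stratum $\Sigma$ of $x$ in the
stratification of \cite{GL} is $\{w=0\}$. The vector field
$\eta=\sum(1+\lambda_j/2)w_jD_{w_j}$ has trace $t(x)$, and its flow is
written $w\mapsto\gep^\eta w$.

Let $W_s$ be the little Weyl group of $\kp_s$, $\Phi_s^+$ its set of
indivisible positive restricted roots, and $r_\alpha$ the reflections. Put
$k_\alpha=(m_\alpha+m_{2\alpha})/2$, where $m_\alpha$ is the multiplicity
of $\alpha$. For an irreducible character $\chi$ of $W_s$, let $j_\chi$ be
the lowest degree in which it occurs in the symmetric algebra of a Cartan
subspace, and let
$$c_\chi=\sum_{\alpha\in\Phi_s^+}k_\alpha\bigl(1-\chi(r_\alpha)/\chi(1)\bigr).$$
The pair is \textsl{nice} if all $k_\alpha\le1$ (see \cite{SEKI,LS}).

In the rest of this section $\kg$ is semisimple.

\subsection{$b$-functions}

A polynomial $b$ is a $b(\eta)$-function at $x$ if the ideal defining $\MF$
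contains $b(\eta)+R$, where $R$ is a convergent sum of operators of strictly
positive weight for $\eta$. This depends only on the restriction of $\MF$ to
the transversal. These polynomials form an ideal, and we denote its
generator by $b_\Sigma$.

\begin{thm}\label{thm:b}
Let $\Sigma$ be the stratum of $x=s+n$, and assume it is not open. For every
$F$, the roots of $b_\Sigma$ lie in $\beta_s+\frac12\N$, and $\beta_s$ is a
root. Moreover
$$\beta_s=\min_\chi\,(j_\chi-c_\chi).$$
\end{thm}

Recall that $\MF$ is tame along $\Sigma$ when the roots are greater than
$-t(x)$.

\begin{cor}\label{cor:tame}
If the pair is nice, then $\lambda(x)\ge\rank\kp_s$ for all $x=s+n$, and
$\MF$ is tame along every stratum. Otherwise there is a stratum of
codimension one along which no $\MF$ is tame.
\end{cor}

\begin{rmk}\label{rem:GL}
Theorem 1.7.2 of \cite{GL}, in the arXiv version, bounds the roots below by
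a number $\mu_\Sigma$ formed from the distinguished nilpotent elements only.
This restriction is not permissible. For $(\ksl_3,\kso_3)$ the distinguished
elements are regular and $\mu_{\{0\}}=0$. But $\beta_0=-1/2$, as one sees
from the subregular orbit ($t=9/2$, $d=5$) or from the character of degree
two. The periods $\oint\det(T-x)^{-1/2}dT$ are solutions of degree $-1/2$.
The step at fault is proposition 3.4.7 there, which we do not use. The
tameness of $\MF$ when $\lambda>0$ is not affected.
\end{rmk}

\subsection{Real forms}

Let $\kg_\R=\kk_\R\oplus\kp_\R$ be a real form of the pair; $\kk_\R$ need
not be compact. For $s\in\kp_\R$ semisimple, define $\beta_s^\R$ as
$\beta_s$ but with real nilpotent elements only. Put
$$\delta(\kp_\R)=\min\Bigl\{\,\frac{t(x)}{d(x)-t(x)}\Bigm|
x\in\kp_\R,\ t(x)<d(x)\Bigr\}\in(0,\infty].$$
Thus $p<\delta(\kp_\R)$ if and only if $t(s+n)+p\beta_s^\R>0$ for all real
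$s+n$.

\begin{thm}\label{thm:Lp}
Let $1\le p<\infty$. If $p<\delta(\kp_\R)$, every distribution solution of
every $\MF$ on $\kp_\R$ is an $L^p_{loc}$ function. If
$p\ge\delta(\kp_\R)$, there is a tempered invariant eigendistribution which
is not an $L^p_{loc}$ function.
\end{thm}

For example, $\delta=2/(d-2)$ for an indefinite pair of rank one and
dimension $d\ge3$, and $\delta=2$ for the pair of \cite{HAR}. For the Lie
algebra $\ksl_n(\HH)$, $n\ge2$, one finds $\delta=1+2/n$, where the general
bounds of \cite{GL,GGH} give $1+1/n$.

\begin{thm}\label{thm:list}
All invariant eigendistributions on $\kp_\R$ are locally integrable if and
only if each irreducible factor of the real pair is of one of the following
types:
\begin{enumerate}
\item[(i)] its complexification is nice;
\item[(ii)] $\kk_\R$ is compact;
\item[(iii)] up to the center, it is
$\bigl(\ku(a'+b,a'';\FF),\ \ku(a',a'';\FF)\oplus\ku(b;\FF)\bigr)$
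with $\FF=\R$, $\C$ or $\HH$ and $b\ge a'+a''$.
\end{enumerate}
\end{thm}

\subsection{Symmetric spaces}

Let $G$ be a connected complex group with Lie algebra $\kg$ to which
$\sigma$ extends. Let $G_\R$ and $H$ be the connected subgroups with Lie
algebras $\kg_\R$ and $\kk_\R$, and $X=G_\R/H$. Each semisimple element
$\gamma=g\sigma(g)^{-1}$, $g\in G_\R$, defines a real reductive pair
$\kg_\R^\gamma=\kk_\R^\gamma\oplus\kp_\R^\gamma$.

\begin{thm}\label{thm:X}
All invariant eigendistributions on $X$ are locally integrable if and only
if the condition of theorem \ref{thm:list} holds. More generally, let
$1\le p<\infty$. They are all $L^p_{loc}$ if
$p<\min_\gamma\delta(\kp_\R^\gamma)$, and one of them is not if
$p\ge\delta(\kp_\R)$.
\end{thm}

We do not decide whether these two exponents always coincide.

\section{Growth of solutions}

In this section $\kg$ is reductive. We write $\kp=\kz\oplus\kp'$ for
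$\kz_0\oplus\kp_0$, and $\beta$ for $\beta_0^\R$. Vectors and distributions
are taken on the real form unless otherwise stated.

\subsection{Admissible families}

\begin{dfn}
A family $(u_i)$ of invariant distributions on an open set $U\subset\kp_\R$
is \textsl{admissible} if it is bounded in $\CaD'(U)$ and if, for each
homogeneous $Q\in S(\kp)^K$ of large enough degree,
$$Q(D)u_i=R_{Q,i}u_i,$$
where the $R_{Q,i}$ are differential operators of order $<\deg Q$ whose
coefficients are bounded in $C^\infty(U)$.
\end{dfn}

It suffices to have these equations for a set of $Q$ generating an ideal of
finite codimension. A single solution of $\MF$ is admissible.

\begin{lem}\label{lem:desc}
Let $s$ be semisimple, and let $U^s$ be the set of $v\in U\cap\kp^s$ such
that $\ad v$ is invertible on $\kg/\kg^s$. The restrictions $u_i^s$ of an
admissible family to $U^s$ form an admissible family for $\kg^s$.
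\end{lem}

\begin{proof}
Use the chart $\exp(a)v$, with $v\in U^s$ and $a\in\kk$ orthogonal to
$\kk^s$. In this chart $u_i=1\otimes u_i^s$, so the equations restrict by
setting $a=0$, $D_a=0$. At $a=0$ the $a$-directions span $(\kp^s)^\perp$.
Hence the restriction of $Q(D)$ has the constant principal symbol
$Q|_{\kp^s}$. Finally, $S(\kp^s)^{K^s}$ is finite over the algebra of these
restrictions.
\end{proof}

Here $K^s$ denotes the connected centralizer. The same proof applies to
$\MF$ in the complex domain. As the chart is $K^s$-equivariant, the
operators $R_Q$ obtained on $\kp^s$ are then holomorphic and
$K^s$-invariant.

Now let $n\in\kp'$ be nilpotent. For $z,z'\in\kz$ and $w\in\kp'^y$,
\begin{equation}\label{eq:scale}
\Ad(\gep^{-h/2})\bigl(z+\gep(z'+n+w)\bigr)=z+\gep z'+n+\gep^\eta w .
\end{equation}
Suppose that $u$ is invariant near the segment $[z,z+n]$, and let $f(z,w)$
be its restriction to the transversal at $z+n$. By \eqref{eq:scale}, the
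restriction of $u(z+\gep\,\cdot)$ to the transversal at $n$ is
$f(z+\gep z',\gep^\eta w)$ for small $z',w$. The Jacobian of $\gep^\eta$ is
$\gep^{t(n)}$.

\subsection{Homogeneous solutions}

\begin{lem}\label{lem:hom}
(a) For any $m$, there is a polynomial $b$ with roots in
$\beta_0+\frac12\N$ such that, in the Weyl algebra of $\kp$,
\begin{equation}\label{eq:b}
b(\theta)\equiv\sum_QB_Q\,Q(D)\pmod{\CaD\tau(\kk)}.
\end{equation}
The sum is finite, the $Q$ are homogeneous invariants of degree $\ge m$, and
each $B_Q$ is invariant with $[\theta,B_Q]=(\deg Q)B_Q$.

(b) Let $v\ne0$ be an invariant distribution on $\kp_\R$, homogeneous of
real degree $r$ and annihilated by the invariants of large degree. Then
$r\ge\beta$. If $r=\beta<0$, the support of $v$ contains a nilpotent $n$
with $t(n)=\dim\kp'+\beta$.
\end{lem}

\begin{proof}
(a) This is \cite[proposition 3.4.2]{GL}, and we recall the argument. The
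Fourier transform of the module defined by $\tau(\kk)$ and the $Q(D)$ is
supported by the nilpotent cone. Let $e$ be a section killed by $\tau(\kk)$,
and take $n$ in an orbit of maximal dimension of its support. On the
transversal, $e$ is supported at the point $n$. By \eqref{eq:scale},
$\theta$ acts on it as $\theta_\kz+\eta$. On sections supported at $n$, this
operator is locally finite with eigenvalues in
\begin{equation}\label{eq:eig}
-\dim\kz-t(n)-\tfrac12\N .
\end{equation}
So a polynomial in $\theta$ with such roots removes the orbit from the
support. There are finitely many orbits, and the Fourier transform changes
$\theta$ into $-\theta-\dim\kp$. This gives \eqref{eq:b}. We then average
the $B_Q$ over $K$ and keep their parts of the right weight.

(b) A homogeneous distribution is tempered. Its transform $\hat v$ has
degree $-\dim\kp-r$ and is supported by the \textsl{real} nilpotent cone,
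which is also a finite union of orbits. Choose $n$ as in (a). Then
\eqref{eq:eig} gives $r\ge t(n)-\dim\kp'\ge\beta$.

If $r=\beta<0$, then $n\neq0$ and both inequalities are equalities. Hence
$\hat v$ is, near $n$, a nonzero smooth density on the orbit. Its wave front
set contains the conormal bundle of the orbit, and so contains $(n,\pm n)$
because $\kappa([\kk,n],n)=0$. For a homogeneous distribution and
$x,\xi\ne0$, one has $(x,\xi)\in WF(v)$ if and only if
$(\xi,-x)\in WF(\hat v)$ \cite[theorem 8.1.8]{HOR}. Therefore $n$ is in the
support of $v$.
\end{proof}

\subsection{The principal part}

\begin{prop}\label{prop:exp}
Let $(u_i)$ be admissible on $U$, and let $z$ vary in a compact subset of
$U\cap\kz$. As $\gep\to0$, uniformly in $(i,z)$, we have in
$\CaD'(\kp_\R)$
$$u_i(z+\gep\,\cdot)=\gep^\beta\sum_{j=0}^J(\log\gep)^jv_{i,z,j}
+O(\gep^{\beta+1/4}).$$
The $v_{i,z,j}$ are bounded, and continuous in $z$. For given $(i,z)$, the
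nonzero coefficient of highest index satisfies the hypotheses of lemma
\ref{lem:hom}(b) with $r=\beta$.
\end{prop}

\begin{proof}
We work on a fixed ball and put $u_\gep=u_i(z+\gep\,\cdot)$. The rescaled
equations read $Q(D)u_\gep=\gep R_\gep u_\gep$, where $R_\gep$ has bounded
coefficients. Since $\theta u_\gep=\gep\partial_\gep u_\gep$, formula
\eqref{eq:b} gives
$$b(\gep\partial_\gep)u_\gep=\gep R'_\gep u_\gep,$$
with $R'_\gep$ bounded as well. By the Banach--Steinhaus theorem,
$u_\gep=O(\gep^a)$ uniformly for some $a\le\beta-\frac34$. We take
$a\in\beta-\frac34+\Z$, so that $a+1$ is never a root of $b$. Integrating
the differential equation in $\gep$, we get
$$u_\gep=\sum_{r<a+1}\sum_j\gep^r(\log\gep)^jv_{r,j}+O(\gep^{a+1})$$
uniformly. Here $r$ runs over roots of $b$, and the $v_{r,j}$ are bounded.

Fix $(i,z)$ and consider the dominant nonzero term, if there is one. Its
coefficient is the limit of $u_\gep/\gep^r(\log\gep)^j$. It is therefore
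homogeneous of degree $r$, invariant, and killed by the $Q(D)$. Lemma
\ref{lem:hom}(b) gives $r\ge\beta$.

If $a+1<\beta$, the sum is thus zero and we may replace $a$ by $a+1$. When
we reach $a=\beta-\frac34$, only $r=\beta$ remains. The coefficients are
uniform limits of combinations of values of $u_\gep$, so they are continuous
in $z$.
\end{proof}

We call $(v_{i,z,j})_j$ the \textsl{principal part} of $u_i$ at $z$. At an
arbitrary semisimple point $s$, the principal part of $u$ is by definition
that of $u^s$, and its exponent is $\beta_s^\R$. The uniformity in
proposition \ref{prop:exp} has the following consequence.

\medskip
$(*)$ \textsl{Suppose the members of an admissible family have zero
principal part at $s$. Let $u$ be a weak limit of averages of these members,
taken with complex measures of bounded total mass. Then
$u^s(s+\gep\,\cdot)=O(\gep^{\beta_s^\R+1/4})$.}

\subsection{$L^p$ estimates}

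\begin{prop}\label{prop:Lp}
Let $1\le p<\delta(\kp_\R)$. An admissible family on $U$ is bounded in $L^p$
near each point $x=s+n$ such that the segment $[s,x]$ is contained in $U$.
\end{prop}

\begin{proof}
We use induction on $\dim\kp'$. If $\kp'=0$, the equations express all
derivatives of some order through lower ones, and the family is bounded in
$C^\infty$. If $s\notin\kz$, we apply lemma \ref{lem:desc} and the induction
hypothesis. This is allowed because the slices of $\kp^s$ are slices of
$\kp$, so that $\delta(\kp_\R^s)\ge\delta(\kp_\R)$.

Let now $s\in\kz$. We use a second, descending, induction on the dimension
of the orbit of $n$. Choose $\beta'<\beta$ with $t(n)+p\beta'>0$. Since
$\beta'<0$, we also have $t(n)+\beta'>0$. By proposition \ref{prop:exp}, the
distributions
$$\gep^{-\beta'}u_i(z+\gep\,\cdot),\qquad z\in\kz\text{ near }s,$$
form an admissible family on any given ball once $\gep$ is small.

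For small $w\ne0$, the point $n+w$ is either not nilpotent or in an orbit of
larger dimension. By the induction hypotheses, the rescaled family is
therefore bounded in $L^p$ near each point $z'+n+w$, $w\ne0$, for $\gep$
small. Let $f_i$ be the restriction of $u_i$ to the transversal. By
\eqref{eq:scale} and a finite covering argument, for $\gep\le\gep_0$ the
distributions
\begin{equation}\label{eq:f}
\gep^{-\beta'}f_i(z+\gep z',\gep^\eta w)
\end{equation}
are bounded in $\CaD'$ near $(z',w)=(0,0)$, and bounded in $L^p$ when $z'$
is small and $w$ stays in a given small annulus.

Let $\chi(w)$ be a cutoff function equal to $1$ near $0$, and
$\chi_\gep(w)=\chi(\gep^{-\eta}w)$. Integrating the $L^p$ bound over $z$
gives, on a neighborhood of $(s,0)$,
$$\|(\chi_\gep-\chi_{\gep/2})f_i\|_{L^p}^p\le C\gep^{t(n)+p\beta'}.$$
Next, cut a test function $\varphi(z,w)$ into pieces of width $\gep$ in $z$.
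The bound in $\CaD'$ for \eqref{eq:f} gives
$\langle\chi_\gep f_i,\varphi\rangle=O(\gep^{t(n)+\beta'})$, which tends to
$0$. With $\gep_k=2^{-k}\gep_0$ we conclude that
$$\chi_{\gep_0}f_i=\sum_{k\ge0}(\chi_{\gep_k}-\chi_{\gep_{k+1}})f_i$$
as distributions. The series converges in $L^p$, uniformly in $i$.
\end{proof}

\begin{prop}\label{prop:van}
Assume that $p\ge1$ and $\dim\kp'+\beta+p\beta\le0$. If $u$ is admissible
and $L^p_{loc}$, its principal part is zero at every point of $U\cap\kz$.
\end{prop}

\begin{proof}
The hypothesis forces $\beta<0$ unless $\kp'=0$, a case we exclude. Suppose
that $v_{z_0,j}\ne0$ for some $z_0$, with $j$ as large as possible. By lemma
\ref{lem:hom}(b), its support contains a nilpotent $n$ with
$t(n)=\dim\kp'+\beta$. The support is conic, so we may take $n$ small.
Choose $\varphi$ supported near $n$ with
$\langle v_{z_0,j},\varphi\rangle\ne0$. By continuity in $z$,
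$$|\langle u(z+\gep\,\cdot),\varphi\rangle|\ge C\gep^\beta$$
for $z$ near $z_0$ and $\gep$ small.

On the other hand, let $f\in L^p$ be the restriction of $u$ to the
transversal at $z_0+n$, and $B$ a small ball of $\kp'^y$. By
\eqref{eq:scale} and H\"older's inequality,
$$\int|\langle u(z+\gep\,\cdot),\varphi\rangle|^p\,dz
\le C\gep^{-t(n)}\iint_{w\in\gep^\eta B}|f|^p\,dz\,dw=o(\gep^{-t(n)}).$$
Hence $t(n)+p\beta>0$, a contradiction.
\end{proof}

\subsection{Fourier transforms of orbital measures}

Assume now that $\kg$ is semisimple. Let $P=(P_1,\dots,P_l)$ be basic
homogeneous invariants, real on $\kp_\R$. We call $c\in\R^l$
\textsl{regular} if it lies outside the discriminant. The complex fiber
$Z_c=P^{-1}(c)$ is then one regular semisimple orbit, along which $P$ is a
submersion. Let $\mu_c$ be the invariant measure $dx/dP$ on its real points,
so that $\psi(P(x))\,dx=\int\psi(c)\mu_c\,dc$.

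Let $s\in\kp_\R$ be semisimple and $m=\dim\kp-\dim\kp^s$. Choose a basis
$(a_j)$ of the orthogonal complement of $\kk_\R^s$ in $\kk_\R$. The linear
forms $\xi_j=\tau(a_j)\kappa(s,\xi)$ have common kernel $\kp^s$. We write
$\xi''=(\xi_1,\dots,\xi_m)$.

\begin{lem}\label{lem:meas}
The measures $\mu_c$ are tempered, locally uniformly in $c$. For $c$ fixed,
the distributions $N^{m/2}e^{iN\kappa(s,\xi)}\mu_c$, $N\ge1$, are bounded in
the space of tempered distributions.
\end{lem}

\begin{proof}
By the Nullstellensatz, a power of the discriminant lies in the ideal of the
$l\times l$ minors $M_I$ of $dP$. So $\max|M_I|\ge C^{-1}R^{-A}$ on
$Z_c\cap\{|\xi|\le R\}$, for $R\ge1$. Where $M_I\neq0$, the measure $\mu_c$
is $|M_I|^{-1}$ times the Lebesgue measure in the remaining coordinates, and
the projection on these coordinates has a bounded number of sheets. This
proves the first assertion.

If $\xi\in Z_c\cap\kp^s$, then $\kg^\xi\subset\kg^s$, and so
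$[\kk,\xi]\supset(\kp^s)^\perp$. Thus $Z_c$ is transversal to $\kp^s$. Keep
only the minors formed with derivatives along $\kp^s$. The Nullstellensatz
now gives $|\xi''|+\max|M_I|\ge C^{-1}R^{-A}$ on $Z_c\cap\{|\xi|\le R\}$. It
follows that, for some $A'$,
\begin{equation}\label{eq:vol}
\mu_c\{|\xi''|\le r,\ |\xi|\le R\}\le CR^{A'}r^m .
\end{equation}
Indeed, the previous argument applies if $r\le R^{-A}/2C$, and for larger
$r$ the bound follows from temperedness.

The operator $L=(1+N|\xi''|^2)^{-1}(1-i\sum\xi_j\tau(a_j))$ fixes
$e^{iN\kappa(s,\xi)}$, and the $\tau(a_j)$ preserve $\mu_c$. Integrating by
parts repeatedly, we get, for a Schwartz function $g$ and any $k$,
$$\Bigl|\int e^{iN\kappa(s,\xi)}g\,d\mu_c\Bigr|
\le C_{g,k}\int(1+N|\xi''|^2)^{-k}(1+|\xi|)^{-k}d\mu_c .$$
For large $k$ this is $O(N^{-m/2})$ by \eqref{eq:vol}.
\end{proof}

Hence $\hat\mu_c(x)=\int e^{i\kappa(x,\xi)}d\mu_c(\xi)$ is a tempered
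invariant eigendistribution, and it depends continuously on $c$.

\begin{prop}\label{prop:sharp}
If $\beta_s^\R<0$, there are a regular $c$ and $N>0$ such that the principal
part of $\hat\mu_c$ at $Ns$ is not zero.
\end{prop}

\begin{proof}
Take a real nilpotent $n\in\kp_s$ with $t=t(s+n)$ minimal. Choose a real
regular semisimple point $\xi_0=z+n+w_0$ of the transversal, close to $s+n$.
Its centralizer in $\kp$ is a Cartan subspace containing $s$; let $W$ be its
Weyl group. For generic $\xi_0$ we have
$\kappa(s,g\xi_0)\ne\kappa(s,\xi_0)$ for all $g\in W$ with $gs\ne s$. Put
$c=P(\xi_0)$ and
$$u_N(x)=N^{m/2}e^{-iN\kappa(s,\xi_0)}\hat\mu_c(Ns+x).$$

By lemma \ref{lem:meas}, $(u_N)$ is bounded. The charts
$(a,v)\mapsto\exp(a/N)(Ns+v)-Ns$ converge in $C^\infty$ to the linear
isomorphism $(a,v)\mapsto[a,s]+v$. The proof of lemma \ref{lem:desc}
therefore shows that the restrictions $u_N^s$ to $\kp^s$ form an admissible
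family on any ball, for $N$ large.

We compute their limit by stationary phase. The critical set of
$\kappa(s,\cdot)$ on $Z_c$ is $Z_c\cap\kp^s$. The normal Hessian at $\xi$ is
$-\kappa([a,s],[a,\xi])$, which is nondegenerate because $\ad s$ and
$\ad\xi$ are invertible on $\kg/\kg^s$. By the choice of $\xi_0$, the
critical points with value $\kappa(s,\xi_0)$ are the real points of
$K^s\xi_0$. For such a point $\xi$, the eigenvalues of $\ad(\xi-s)$ are
small. The Hessian then stays nondegenerate on the segment from $s$ to
$\xi$, so its signature does not depend on $\xi$.

Averaging over $N\in[\Lambda,2\Lambda]$ eliminates the other critical values
as $\Lambda\to\infty$. Hence the averages of $u^s_N$ converge to a nonzero
multiple of $\hat\nu$, where $\nu$ is a positive smooth invariant density on
the real points of $K^s\xi_0$. Stationary phase gives this first for test
functions with compactly supported Fourier transform, and lemma
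\ref{lem:meas} extends it to all test functions.

The support of $\nu$ is a finite union of real orbits. So $\nu$ is bounded
below by a multiple of the translate by $z$ of the measure $\mu'_{c'}$ of
$\kp_s$, where $c'=P'(n+w_0)$ and the primes refer to $\kp_s$. Let $e$ be
the sum of the degrees of the $P'_j$, and let $\gep\cdot c'$ be the value of
$P'$ at $\gep(n+w_0)$. We have $P'(n+\gep^\eta w)=\gep\cdot P'(n+w)$. For a
bounded neighborhood $\Omega$ of $n$, this gives
$$\mu'_{c'}(\gep^{-1}\Omega)=\gep^{e-\dim\kp_s}\mu'_{\gep\cdot c'}(\Omega)
\ge C\gep^{e-\dim\kp_s}\gep^{t-e}=C\gep^{\beta_s^\R}.$$
Choose a test function $\varphi$ with $\hat\varphi\ge0$ everywhere and
$\hat\varphi>0$ on a large ball. Then
$\langle\hat\nu(\gep\,\cdot),\varphi\rangle\ge C\gep^{\beta_s^\R}$. By
$(*)$, the principal parts of the $u_N^s$ at $0$ cannot all vanish.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:Lp}]
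The first assertion is proposition \ref{prop:Lp}. If
$p\ge\delta(\kp_\R)$, there is a real $s$ with $\beta_s^\R<0$ and
\begin{equation}\label{eq:bad}
\dim\kp_s+(1+p)\beta_s^\R\le0 .
\end{equation}
By proposition \ref{prop:van}, applied on $\kp^s$, the distribution
$\hat\mu_c$ of proposition \ref{prop:sharp} is not $L^p_{loc}$.
\end{proof}

\section{Roots, real forms and symmetric spaces}

\subsection{The smallest root}

Let $\kg$ be semisimple, $\ka$ a Cartan subspace and $W$ its Weyl group. We
use two facts on radial parts.

\smallskip
(R1) The radial part of $Q(D)$, $Q\in S(\kp)^K$, is the restriction to
$W$-invariant functions of $Q|_\ka(T)$, where
$T_\xi=\partial_\xi+\sum_{\alpha>0}k_\alpha\frac{\alpha(\xi)}{\alpha}(1-r_\alpha)$
are the Dunkl operators \cite{HECK}.

(R2) The radial part maps the algebra $\CaD^K$ of invariant polynomial
operators \textsl{onto} the spherical Cherednik algebra $A$. This algebra is
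a free $(\C[\kp]^K,S(\kp)^K)$-bimodule of rank $|W|$ \cite[\S1, \S2]{BLNS}.

\smallskip
In particular, if $F$ is maximal, $\MF$ is a connection of rank $|W|$ on the
regular set. Let $E$ be its space of holomorphic solutions near a regular
point $x_0\in\ka$, for the augmentation ideal $F=S_+$.

\begin{prop}\label{prop:E}
The smallest eigenvalue of $\theta$ on $E$ is
$\beta_0=\min_\chi(j_\chi-c_\chi)$.
\end{prop}

\begin{proof}
The eigenvalues are computed as in Opdam \cite{OPD}. Extend $f\in E$
invariantly to a neighborhood of $Wx_0$, and put $\ell_f(q)=(q(T)f)(x_0)$.
This identifies $E$ with the dual of the coinvariant algebra of $S(\ka)$. We
have $\theta=\sum x_iT_i-\sum k_\alpha(1-r_\alpha)$. Hence, for $q$
homogeneous,
$$\ell_{\theta f}(q)=\ell_f\Bigl(x_0q+(\deg q)q-\sum k_\alpha(1-r_\alpha)q\Bigr).$$
This operator is triangular for the degree. Its eigenvalues are the numbers
$j-c_\chi$ such that $\chi$ occurs in degree $j$. By \eqref{eq:b} they are
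all $\ge\beta_0$.

It remains to see that $\beta_0$ is an eigenvalue. This is clear if
$\beta_0=0$. Otherwise, let $b_0$ be the minimal polynomial of $\theta$ on
$E$. By (R2), $A/AS_+$ has no torsion over $\C[\kp]^K$. So an element of $A$
which kills $E$ lies in $AS_+$, and
\begin{equation}\label{eq:b0}
b_0(\theta)\in\CaD^KS_++J,
\end{equation}
where $J$ is the kernel of the radial part. The two-sided ideal $J$ is
graded. It is also stable under the Fourier transform, which is a product of
exponentials of $\ad\kappa(x,x)$ and $\ad\kappa(D,D)$.

Regard $\kp$ as a real pair. Then $t$ and $d$ are doubled, and its exponent
$\beta_0^\R$ is $2\beta_0$. By proposition \ref{prop:sharp}, some
$\hat\mu_c$ has at $0$ a dominant term $v\ne0$ of degree $2\beta_0$. This
$v$ is killed by $S_+$ and by its complex conjugate. The measure $\mu_c$ is
a limit of smooth functions of $P$, so it is killed by $J$. The same is then
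true of $\hat\mu_c$ and of $v$, and \eqref{eq:b0} gives $b_0(\theta)v=0$.

By \eqref{eq:b}, the eigenvalues of $\theta$ and $\bar\theta$ on the finite
dimensional space $\C[\theta]v$ are $\ge\beta_0$. But
$\theta+\bar\theta=2\beta_0$ on this space. So $\beta_0$ is the only
eigenvalue of $\theta$ there, and $b_0(\beta_0)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:b}]
The formula for $\beta_s$ is proposition \ref{prop:E} for $\kp_s$. After
conjugation we may assume that $n$ is small.

\textsl{Lower bound.} Let $\theta'$ be the Euler vector field of $\kp_s$,
and apply \eqref{eq:b} to $\kp_s$. By lemma \ref{lem:desc} and the remark
after it, the restriction of $\MF$ to $\kp^s$ satisfies the equation
$b(\theta')-\sum B_QR_Q$. Here $b$ has its roots in $\beta_s+\frac12\N$. The
operator $\sum B_QR_Q$ is $K^s$-invariant, and is a sum of terms of
$\theta'$-weight $\ge1$.

Modulo $\tau(h)$, we may replace $\theta'$ by the generator of the group
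$\gep\Ad(\gep^{-h/2})$ acting on $\kp_s$. Take the coordinates $a$ in an
$\ad h$-stable complement of $\kk^x$ in $\kk^s$. This generator is then
$\eta$ plus a linear vector field in $a$. Restriction to the transversal
therefore preserves weights, and $b$ is a $b(\eta)$-function.

\textsl{The bound is attained.} Passing to a quotient, we may assume that
$F$ is maximal. Choose a small $w_0$ such that $x_0=n+w_0$ is regular
semisimple in $\kp_s$, and let $\ka$ be its centralizer in $\kp^s$. Let $f$
be a holomorphic solution, continued to the points $z+\gep x$ with
$z\in\kz_s$ near $s$, $x$ near $x_0$, and $\gep>0$ small. Put
$f_{z,\gep}(x)=f(z+\gep x)$.

On $\ka$, the equations satisfied by $f_{z,\gep}$ have constant principal
symbols $Q|_\ka$, and they are holomorphic at $\gep=0$. There they become
the radial parts, for the pair $\kg^s$, of the operators $Q|_{\kp^s}(D)$,
$Q\in S_+$. Let $q$ run over a basis of the $W$-harmonic polynomials, and
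let $\Phi=(q(D)f_{z,\gep})_q$. Reducing $q(D)\theta$ modulo the equations,
we get a system of rank $|W|$,
\begin{equation}\label{eq:ode}
\gep\partial_\gep\Phi=M(z,\gep,x)\Phi,
\end{equation}
with $M$ holomorphic near $(s,0,x_0)$. In particular, $f_{z,\gep}$ has
moderate growth, uniformly in $(z,x)$.

Proposition \ref{prop:E} provides a solution $f_0\ne0$ on $\kp_s$,
homogeneous of degree $\beta_s$. Extended as a constant along $\kz_s$, it
solves the limit equations. So $\beta_s$ is an eigenvalue of $M(s,0,x_0)$.
Hence \eqref{eq:ode} has, at $(s,x_0)$, a solution which is not
$O(\gep^{\beta_s+1/4})$. As the connection has rank $|W|$, this solution
comes from some $f$.

Suppose now that all roots of $b_\Sigma$ are $\ge\beta_s+\frac12$, and put
$g_\gep(z,w)=f(z+\gep(n+w))$. By \eqref{eq:scale}, $g_\gep$ is obtained from
a solution on the transversal by the dilation $\gep^\eta$. Thus
$$b_\Sigma(\gep\partial_\gep)g_\gep=\gep^{1/2}R_\gep(z,w,D_z,D_w)g_\gep$$
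near $(s,w_0)$, where $R_\gep$ has bounded holomorphic coefficients. By
Cauchy's inequalities, a bound $g_\gep=O(\gep^a)$ with $a<\beta_s$ improves
to $O(\gep^{a+1/2})$ on a smaller neighborhood. After finitely many steps we
get $g_\gep=O(\gep^{\beta_s+1/4})$. By invariance and Cauchy's inequalities
again, $\Phi$ satisfies the same bound. This is a contradiction.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:tame}]
We have $\dim\kp_s=\rank\kp_s+2\sum k_\alpha$, so theorem \ref{thm:b} gives
$$\min_n\lambda(s+n)=\rank\kp_s+2\min_\chi\Bigl(j_\chi+
\sum_{\alpha\in\Phi_s^+}k_\alpha\frac{\chi(r_\alpha)}{\chi(1)}\Bigr).$$
In the case of a Lie algebra all $k_\alpha=1$ and
$\lambda(n)=\dim\kg^n\ge\rank\kg$. Hence the last bracket is nonnegative for
every Weyl group when $k=1$.

The bracket is affine in the $W_s$-invariant function $k$. To treat
$0\le k\le1$, it is thus enough to take $k$ with values $0$ and $1$. The
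roots with $k_\alpha=1$ then form a root system, with Weyl group $W'$. Every
constituent $\chi'$ of $\chi|_{W'}$ satisfies $j_{\chi'}\le j_\chi$.
Averaging the inequalities for these $\chi'$ gives the inequality for
$\chi$. So $\lambda\ge\rank\kp_s$ for nice pairs. In particular
$\beta_s>-\frac12\dim\kp_s>-t(x)$ on every stratum which is not open.

If some $k_\alpha>1$, the corresponding slice has rank one and dimension
$d\ge4$. Its regular nilpotent elements have $t=2$ and give a stratum of
codimension one. There $\beta_s=2-d\le-t$.
\end{proof}

\subsection{Classification of the real forms}

Call a real pair \textsl{good} if $\lambda(x)>0$ for all real $x$ with
$d(x)>0$. This means exactly that $\delta(\kp_\R)>1$. It holds for a product
if and only if it holds for each factor.

Denote by $V[j]$ the eigenspaces of $h$ in a space $V$. The eigenvalue $-j$
has multiplicity $\dim\kp_s[j]-\dim\kk^s[j+2]$ on $\kp_s^y$, and
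$\dim\kp_s[1]=\dim\kk^s[1]$. Moreover $\ad s$ exchanges the $\kk$ and $\kp$
parts of $(\kg^s)^\perp$ and commutes with $h$. Therefore
\begin{equation}\label{eq:lam}
\lambda(x)=\Delta(h)+\dim\kp_s[0]+\dim\kp_s[1],\qquad
\Delta(h)=\sum_{j>0}j\,(\dim\kp[j]-\dim\kk[j]).
\end{equation}
The function $\Delta$ is the difference $\rho_\kp-\rho_\kk$ which governs
temperedness in the work of Benoist and Kobayashi \cite{BK}; see \cite{MO}
for its strict positivity.

\begin{lem}\label{lem:real}
Let $x=s+n$ be a point of the complex space $\kp$, with $n\ne0$ and
$\lambda(x)\le0$. If $h$ is $K$-conjugate to an element of $\kk_\R$, the
real pair is not good.
\end{lem}

\begin{proof}
We may assume that $h$ is real. The orbit $K^hn$ is Zariski open in
$\kp[2]$, so we may also assume that $n$ is real. Then $y$ is real. The
centralizer of the triple is a real reductive pair. After another
conjugation, $s$ lies in the complexification of one of its real Cartan
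subspaces. A generic real point $s'$ of this subspace satisfies
$\kp_{s'}\subset\kp_s$. By \eqref{eq:lam}, $\lambda(s'+n)\le\lambda(x)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:list}]
By theorem \ref{thm:Lp}, we have to find the good irreducible pairs.

Type (i) is good by corollary \ref{cor:tame}. In type (ii) there is no
nonzero real nilpotent element. In type (iii), put $a=a'+a''$ and
$e=\dim_\R\FF$. Let $y_1\ge y_2\ge\dots>0$ be the positive eigenvalues of a
real $h\ne0$ on $\FF^{a',a''}$. Then
$$\Delta(h)=\sum_iy_i\bigl(eb-e(a-2i)-2(e-1)\bigr)
\ge\bigl(e(b-a)+2\bigr)\sum_iy_i>0,$$
and the pair is good by \eqref{eq:lam}.

Conversely, suppose that the complexification is not nice. A regular
nilpotent element of a slice of rank one has $\lambda=4-d$. So a complex
pair regarded as real is not good, and we may assume that $\kg$ is simple.
In rank one, if $\kk_\R$ is not compact, then $\kappa$ is indefinite on
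$\kp_\R$. Its null cone contains real regular points, and the pair is not
good.

The remaining pairs appear in the table below, in which $\mathrm{DIII}_4$ is
regarded as $\mathrm{BDI}(2,6)$. For $\mathrm{AIII}(a,b)$,
$\mathrm{BDI}(a,b)$ and $\mathrm{CII}(a,b)$ we have $2\le a\le b$ and
$r=b-a$. The algebra $\kk$ is then $\mathfrak s(\kgl_a\oplus\kgl_b)$,
$\kso_a\oplus\kso_b$ and $\ksp_{2a}\oplus\ksp_{2b}$ respectively.

Each line gives a slice, the element $h$ of a triple in this slice, and
$\lambda$. We write $h$ in the usual coordinates and omit zeros; a semicolon
separates the factors of $\kk$. The last column gives real forms of the
largest simple factor of $\kk$ (of all of $\kk$ in line 7) for which $h$ is
conjugate to a real element.

{\footnotesize
$$\begin{array}{rlllcl}
&\text{pair}&\text{slice}&h&\lambda&\text{real forms}\\\hline
1&\mathrm{AII}&\mathrm{BDI}(1,5)&(1,1)&-1&\text{all noncompact}\\
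2&\mathrm{AIII},\ r\ge1&\mathrm{AIII}(1,r+1)&(0;2,-2)&2-2r&
 \ksl_b(\R),\text{ indefinite }\mathfrak{su}\\
3&\mathrm{AIII},\ r\ge2&\mathrm{AIII}(2,r+2)&(0;2,2,-2,-2)&8-4r&\ksl_{b/2}(\HH)\\
4&\mathrm{BDI},\ r\ge3&\mathrm{BDI}(1,r+1)&(0;2)&3-r&\text{indefinite }\kso\\
5&\mathrm{BDI},\ r\ge4&\mathrm{BDI}(2,r+2)&(0;2,2)&8-2r&\kso^*(b)\\
6&\mathrm{CII},\ r\ge1&\mathrm{CII}(1,r+1)&(0;2,2)&-4r&\text{all noncompact}\\
7&\mathrm{CII},\ r=0&\mathrm{BDI}(1,5)&(1,1;1,1)&-1&\text{no compact factor}\\
8&\mathrm{DIII}_n,\ n\ge5&\mathrm{DIII}_3\text{ or }\mathrm{DIII}_4&(2,-2)&
 -2\text{ or }0&\ksl_n(\R),\text{ indefinite }\mathfrak{su}\\
9&\mathrm{DIII}_n,\ n\ge5&\mathrm{BDI}(1,5)&(1,1,-1,-1)&-1&\ksl_{n/2}(\HH)\\
10&\mathrm{EIII}&\mathrm{AIII}(1,5)&(2,2;0)&-6&\kso^*(10)\\
11&\mathrm{EIII}&\mathrm{EIII}&(4;0)&0&\text{indefinite }\kso\\
12&\mathrm{EVI}&\mathrm{DIII}_4&(2,2;0)&0&
 \kso^*(12),\ \kso(12-q,q),\ q=2,4,6\\
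13&\mathrm{EIV},\mathrm{EVII},\mathrm{EIX}&\mathrm{BDI}(1,9)&
 \omega_4^\vee,\ \omega_1^\vee+\omega_6^\vee,\ \omega_6^\vee&-5&\text{all noncompact}
\end{array}$$}

The slices are read from the restricted root systems and their
multiplicities. In line 8 the choice follows the parity of $n$. In slices of
rank one we take the regular nilpotent element. In lines 3 and 5, and in
$\mathrm{DIII}_4$, we take the element with two Jordan blocks of size $3$,
and $\lambda$ is given by \eqref{eq:lam}.

Lines 10 and 12 use the inclusions $\ksl_5\subset\kso_{10}$ and
$\ksl_4\subset\ksl_6\subset\kso_{12}$. Line 13 uses the chain of slices
$\mathrm{BDI}(1,9)\subset\mathrm{EIV}\subset\mathrm{EVII}\subset\mathrm{EIX}$,
that is
$\kso_9\subset\mathfrak f_4\subset\mathfrak e_6\subset\mathfrak e_7$. In
Bourbaki's numbering, the coweights shown vanish on the black nodes and
respect the arrows of the Satake diagram of every noncompact form.

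For line 11, let $h$ be the characteristic of the orbit $2A_2$ of
$\mathfrak e_6$. Then $\kg[0]$, $\kg[2]$ and $\kg[4]$ have dimensions $30$,
$16$ and $8$. The involution equal to $-1$ on $\kg[\pm2]$ and to $1$ on the
other eigenspaces is $\mathrm{EIII}$. Formula \eqref{eq:lam} gives
$\lambda=32-32=0$.

Now compare with Berger's list of real forms \cite{BER}. The forms
$\ksl_{b/2}(\HH)$ and $\kso^*(b)$ occur only when $a$ and $b$ are both even,
so lines 3 and 5 apply to them. Line 12 contains all the noncompact forms of
$\kso_{12}$ that occur. By lemma \ref{lem:real}, in a good pair the largest
simple factor of $\kk_\R$ is thus compact (one of the two factors, in line
7). For $\mathrm{AIII}$, $\mathrm{BDI}$ and $\mathrm{CII}$ this gives type
(iii). In the other cases the existence of a real structure on $\kp$ forces
the rest of $\kk_\R$ to be compact, which gives type (ii).
\end{proof}

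\subsection{Proof of theorem \ref{thm:X}}

\textsl{Sufficiency.} Let $u$ be an invariant eigendistribution and $x=gH$.
The unipotent part of $g\sigma(g)^{-1}$ is $\exp(2n)$, where
$n\in\kp_\R^\gamma$ is nilpotent and $\gamma$ is the semisimple part. The
group $\exp(\R h)\subset H$ contracts $x$ to $\exp(-n)x$. So it is enough to
work near a point $x$ for which $\gamma=g\sigma(g)^{-1}$ is semisimple.

The subspace $Y=G_\R^\gamma x$ is transversal to the $H$-orbits, with
tangent space $\kp_\R^\gamma$. Near $x$, the vectors of
$\kk_\R\cap(\kg^\gamma)^\perp$ span its orthogonal complement. As in lemma
\ref{lem:desc}, an invariant operator with symbol $Q$ at $x$ therefore
restricts to an operator on $Y$ whose principal symbol is
$G_\R^\gamma$-invariant and equal to $Q|_{\kp^\gamma}$ at $x$. In the
coordinates $v\mapsto\exp(v)x$ this symbol is
$$Q|_{\kp^\gamma}\Bigl(\frac{\ad v}{\sinh\ad v}\,\xi\Bigr).$$
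It is congruent to $Q|_{\kp^\gamma}(\xi)$ modulo the components of
$[v,\xi]$, which are the symbols of $\tau(\kk^\gamma)$. The common zeros of
the $Q|_{\kp^\gamma}$ of positive degree are nilpotent, so these
restrictions generate an ideal of finite codimension. Hence $u|_Y$ is
admissible near $0\in\kp_\R^\gamma$. By proposition \ref{prop:Lp}, $u$ is
$L^p$ near $x$ if $p<\delta(\kp_\R^\gamma)$.

Let us check that $\kp_\R^\gamma$ is good when $\kp_\R$ is of one of the
three types. The element $\gamma$ lies in a maximal $\sigma$-split torus of
$G$ \cite{RICH}. So the restricted roots of $\kg^\gamma$ are roots of $\kg$
with the same multiplicities, and type (i) is preserved. Type (ii) is
clearly preserved.

In type (iii), let $\Pi_0$ and $\Pi$ be the definite $b$-planes
corresponding to the base point and to $x$. The pair $\kg_\R^\gamma$ splits
into two factors. The first acts on
$(\Pi\cap\Pi_0)\oplus(\Pi^\perp\cap\Pi_0^\perp)$. It is of type (iii),
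because the dimensions of the two summands differ by $b-a\ge0$. The second
acts on the orthogonal complement, which is contained in $\Pi+\Pi_0$. It is
of type (ii), because $\kk_\R^\gamma$ preserves the definite spaces $\Pi$
and $\Pi_0$.

\smallskip
\textsl{Necessity.} Let $p\ge\delta(\kp_\R)$, and suppose that all invariant
eigendistributions on $X$ are $L^p_{loc}$. Choose $s$ as in \eqref{eq:bad},
and let $z$ be any positive multiple of $s$. We show that every $\hat\mu_c$
has zero principal part at $z$. This contradicts proposition
\ref{prop:sharp}.

Take formally self-adjoint generators $D_1,\dots,D_l$ of the algebra of
invariant operators, with symbols $P_j(-iD)$. Every formally self-adjoint
invariant operator is essentially self-adjoint on $C_c^\infty(X)$
\cite[\S1]{BAN}. By Nelson's criterion \cite[\S9]{NEL}, applied to
$\sum D_j^2$, the closures of the $D_j$ commute strongly. The nuclear
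spectral theorem then gives
$$\langle\psi(D_1,\dots,D_l)f,f'\rangle=\int\psi(c)K_c(f,f')\,d\nu(c).$$
Here $K_c$ is a positive $G_\R$-invariant kernel, and it is defined by an
invariant eigendistribution $\Theta_c$ with eigenvalues $c$.

Let $e_N(v)=\exp(v/N)H$. For $f\in C_c^\infty(\kp_\R)$, let $f_N$ be its
transport by $e_N$ as a half-density. Write
$N^{-1}\cdot c=(N^{-\deg P_j}c_j)_j$. In the chart $e_N$, the operator
$N^{-\deg P_j}D_j$ converges to $P_j(-iD)$ on $C_c^\infty(\kp_\R)$, which is
a core for the latter. So the resolvents converge strongly. For $\psi$
continuous with compact support in the regular set, it follows that
\begin{equation}\label{eq:lim}
\int\psi(N^{-1}\cdot c)K_c(f_N,f'_N)\,d\nu(c)\longrightarrow
\langle\psi(P(-iD))f,f'\rangle .
\end{equation}
The operator on the right is the convolution by a constant multiple of
$\int\psi(c)\hat\mu_c\,dc$.

Let $d=\dim\kp$, and let $B$ be a ball centered at $0$ with
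$z\in\frac12B$. Let $(f^k)$ be an orthonormal basis of the Sobolev space
$H_0^d(B)$, and put
$$M(c,N)=\sum_kK_c(f^k_N,f^k_N).$$
The embedding in $L^2$ is Hilbert--Schmidt, so
$\int M(c,N)\,d\nu(c)=\sum\|f^k\|_{L^2}^2$ is finite and independent of $N$.
By positivity,
$$|K_c(f_N,f'_N)|\le M(c,N)\|f\|_{H^d}\|f'\|_{H^d}.$$
In the chart $e_N$, the kernel $K_c$ is, up to Jacobians tending to $1$, the
pullback of $N^{-d}\Theta_c\circ e_N$ by a submersion which tends to
$(v,v')\mapsto v-v'$. Hence the distributions
$$T_{c,N}=M(c,N)^{-1}N^{-d}\,\Theta_c\circ e_N$$
are bounded on $\frac12B$ for large $N$; we put $T_{c,N}=0$ if $M(c,N)=0$.
When $N^{-1}\cdot c$ is in the support of $\psi$, they form an admissible
family, by the first part of the proof with $\gamma=1$.

Each $T_{c,N}$ is $L^p_{loc}$, so its principal part at $z$ is zero by
proposition \ref{prop:van}. By \eqref{eq:lim}, the averages
$$\int\psi(N^{-1}\cdot c)\,M(c,N)\,T_{c,N}\,d\nu(c)$$
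converge to a nonzero constant times $\int\psi(c)\hat\mu_c\,dc$. By $(*)$,
this last distribution has zero principal part at $z$. The $\hat\mu_c$ form
an admissible family, continuous in $c$, so their principal parts are
continuous in $c$. As $\psi$ is arbitrary, they all vanish.

Taking $p=1$ and using theorem \ref{thm:list} gives the first assertion of
the theorem. \qed

\end{document}
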